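\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Euler Equations]{Variational pseudo-backstepping and the global boundary stabilization of the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we construct a boundary feedback that makes the rest state of the three-dimensional incompressible Euler equations globally asymptotically stable. The domain is any smooth bounded connected one, and the controller acts on any open part of the boundary that meets every boundary component. Such feedbacks were known in two dimensions, by results of Coron and Glass. In three dimensions, prescribing the entering vorticity leads to an overdetermined problem. We use a transformation, reminiscent of the pseudo-backstepping of \"Ozsar{\i} and Batal, that meets the required boundary condition only where the fluid enters. The resulting residual is bounded by the energy dissipated where the fluid leaves. The feedback is time invariant, and its only internal variable is one angle. We prove that the closed loop system has global $H^k$ solutions ($k\ge 3$) for data of any size, with no compatibility condition on the vorticity, and that every solution satisfies $\|u(t)\|_{H^k}\lesssim\min\{\|u(0)\|_{H^k},1/t\}$. The power of $t$ is optimal. Finally, we remove the internal variable when the domain carries a potential flow without stagnation points.
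\end{abstract}

\maketitle

\section{Introduction}
We study the feedback stabilization of a perfect incompressible fluid in a smooth, bounded, connected domain $\Omega\subset\R^3$ with outward unit normal $n$. The model is
\begin{equation}\label{euler}
\begin{cases}
u_t+(u\cdot\nabla)u+\nabla p=0,\quad \dive u=0 & \text{in }\Omega\times\R_+,\\
u\cdot n=0 & \text{on }(\partial\Omega\setminus\Sigma)\times\R_+ .
\end{cases}
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, and $\Sigma$ is a relatively open subset of $\partial\Omega$ that meets every connected component of $\partial\Omega$. The inputs are the normal velocity on $\Sigma$ and the vorticity of the fluid that enters through $\Sigma$. We want to choose them as functions of the current state, so that the flow stays regular and comes to rest.

The open loop problem is well understood. Exact boundary controllability was proved by Coron \cite{Cor96} in two dimensions, using the return method, and by Glass \cite{Gla00} in three dimensions. Those controls are computed in advance from the initial and final states.

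For the closed loop problem, Coron \cite{Cor99} obtained global asymptotic stabilization in simply connected planar domains, and Glass \cite{Gla05} treated multiply connected planar domains. See also \cite{CorBook}. These are the results closest to ours. As far as we know, the three-dimensional problem has remained open, even for small data.

\subsection{Motivation}
Without control, \eqref{euler} conserves energy, and smooth three-dimensional flows bounded by a wall can blow up \cite{CH25}. Moreover, the linearization at rest is $u_t+\nabla p=0$, which freezes the vorticity whatever the input is. Methods that begin by stabilizing this linearization, such as the general forms of backstepping in \cite{GHMXZ26,HL26}, therefore do not apply. We consider the following question.

\begin{prob}\label{prob1}
Is there a time invariant feedback acting on $\Sigma$, with at most finitely many internal variables, for which \eqref{euler} has global regular solutions for data of any size and the rest state is globally asymptotically stable?
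\end{prob}

One can also ask for more.

\begin{prob}\label{prob2}
Can this be done with no internal variable at all?
\end{prob}

We solve Problem \ref{prob1} for every $(\Omega,\Sigma)$ with one internal variable. We solve Problem \ref{prob2} only under a geometric assumption, in Section \ref{sec4}.

To see where the difficulty lies, recall the planar feedback of \cite{Cor99}. With $\omega=\curl u$, it reads
\[
u\cdot n=Mg\ \text{ on }\partial\Omega,\qquad \omega_t=-M\omega\ \text{ where } g<0,\qquad M=K\|\omega\|_{L^\infty},
\]
where $K$ is large and $g$ is the normal trace of a potential flow without stagnation points. This flow sweeps the old vorticity out of the domain, while the new vorticity is made smaller and smaller. In three dimensions, the normal component of the vorticity equation gives
\begin{equation}\label{constraint}
\partial_t(\omega\cdot n)+\dive_{\partial\Omega}\big((\omega\cdot n)u-(u\cdot n)\omega\big)=0\quad\text{on }\partial\Omega .
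\end{equation}
A law for all three components of $\omega$ is thus overdetermined. If one prescribes only the tangential components, then \eqref{constraint} loses a derivative.

There are two further obstacles. Because of vortex stretching, a bound on $\|\omega\|_{L^\infty}$ no longer propagates by itself, so smoothness has to be preserved along trajectories that graze the boundary. The inflow theory of \cite{AKM90,GKM25} avoids such trajectories by assuming that the fluid enters transversally through entire boundary components. This is impossible when $\Sigma$ is small. Also, we do not know whether a potential flow without stagnation points exists for general $(\Omega,\Sigma)$.

\subsection{Pseudo-backstepping}
\"Ozsar{\i} and Batal \cite{OB19} met an overdetermined problem when they tried to transform the Korteweg-de Vries equation into a damped target system. They gave up one boundary condition on the transformation. The target system then acquires a source driven by a boundary trace, and this trace is exactly the one that the equation dissipates. Our construction has a similar structure, with a minimization problem in place of their Volterra kernel.

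Fix an integer $k\ge3$ and put $H=H^k(\R^3;\R^3)$. Let $v\mapsto\tilde v$ be a linear extension operator that is bounded from $H^j(\Omega)$ to $H^j(\R^3)$ for all $j\ge0$. Let $\Pi$ be restriction to $\Omega$ followed by the Leray projection onto divergence free fields tangent to $\partial\Omega$. It is bounded in every $H^j$. The field $\Pi u$ carries the vorticity and the circulations of $u$. We set
\[
N=\{y\in H\,|\,\Pi y=0\}=\{y\in H\,|\,y\text{ is a gradient in }\Omega\}.
\]
Lemma \ref{flowlem} below provides a potential flow $U(\sigma,x)$, with normal trace $g=U\cdot n$, and a weight $\varphi(\sigma,x)$. Both are $1$-periodic in $\sigma$. For a parameter $\lambda\ge1$ we equip $H$ with the inner products
\begin{equation}\label{inner}
(y,z)_\sigma=\sum_{|\alpha|\le k}\lambda^{-2|\alpha|}\int_{\R^3}e^{\lambda\varphi(\sigma,x)}\,\partial^\alpha y\cdot\partial^\alpha z\,dx
\end{equation}
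and the associated norms $\|\cdot\|_\sigma$. Let $P_\sigma$ be the orthogonal projection onto the orthogonal complement of $N$ for \eqref{inner}. Our transformation is
\begin{equation}\label{transform}
w=E_\sigma u:=P_\sigma\tilde u .
\end{equation}
Thus $w$ is the field of least norm on $\R^3$ that differs from $u$ by a gradient in $\Omega$. It is found by solving a linear coercive variational problem, and it depends on $u$ only through $\Pi u$.

The controllers are
\begin{gather}
u\cdot n=Mg(\sigma,\cdot)\ \text{ on }\partial\Omega,\qquad \dot\sigma=M,\qquad M=K\|w\|_\sigma,\label{law1}\\
n\times\partial_n^{k-1}\curl u=n\times\partial_n^{k-1}\curl w^{\rm ext}\quad\text{where }u\cdot n<0,\label{law2}
\end{gather}
where $K>0$ is a constant and $w^{\rm ext}$ is the restriction of $w$ to $\R^3\setminus\overline\Omega$. The only internal variable is $\sigma$, and it matters only modulo $1$.

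Since we work in $H^k$, condition \eqref{law2} needs a weak form. To find it, extend $u$ to $\R^3$ by
\[
b=MU(\sigma,\cdot)+\widetilde{\Pi u}.
\]
Suppose for a moment that $b$ is smooth and that $w$ is smooth up to $\partial\Omega$ from each side, and write $[\,\cdot\,]$ for jumps across $\partial\Omega$. Derivatives of $w$ of order less than $k$ do not jump, so
\[
[\partial_n^{k-1}\curl w]=n\times[\partial_n^kw],\qquad [\partial_n^{k-1}(w_t+b\cdot\nabla w)]=(u\cdot n)[\partial_n^kw].
\]
Since $w$ is orthogonal to all gradients, $\dive\mathcal Aw=0$ in $\R^3$, where $\mathcal A$ is the scalar elliptic operator of order $2k$ defined by \eqref{inner}. The most singular term of this identity on $\partial\Omega$ gives $n\cdot[\partial_n^kw]=0$. Hence \eqref{law2} says precisely that $w_t+b\cdot\nabla w$ is of class $H^k$ across the inflow part of the boundary. This leads to the following definition, in which $C_b^\infty$ denotes the smooth functions that are bounded together with all their derivatives.

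\begin{defn}\label{defsol}
We say that $w$ satisfies the \emph{inflow condition} for $b$ on a compact time interval if that interval is a finite union of compact intervals $I$ with the following property. There are disjoint compact sets $\Gamma^\pm\subset\partial\Omega$ that contain $\{\pm b(t)\cdot n>0\}$ for a.e.\ $t\in I$, and
\begin{equation}\label{weaklaw}
\chi\,(w_t+b\cdot\nabla w)\in L^2(I;H)\quad\text{for every }\chi\in C_b^\infty(\R^3)\text{ vanishing near }\Gamma^+ .
\end{equation}
A \emph{solution of the closed loop system} on $[0,T)$ is a pair $u\in C([0,T);H^k(\Omega))$, $\sigma\in C^1([0,T))$ such that \eqref{euler} holds for some distribution $p$, \eqref{law1} holds, and $w=E_\sigma u$ satisfies the inflow condition on each compact subinterval.
\end{defn}

An exact backstepping transformation would make $w$ solve a damped transport equation in $H$. This would force $[\partial_n^kw]=0$ also where $u\cdot n>0$, and no boundary condition can be imposed there. This is the condition that we give up. The price is a residual in the target system, see \eqref{modtarget}, which is spread over all of $\R^3$ and so reaches the inflow region. The main estimate, Lemma \ref{reslem}, bounds it there by the energy lost at the outflow.

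Several ingredients come from elsewhere. Tracking a potential flow whose amplitude is proportional to the state is the phantom tracking method of Coron \cite{Cor99,Cor13}. Weights that decrease along a flow are also used in \cite{Cor99}. Transporting the velocity modulo gradients is the impulse formulation of the Euler equations \cite{Ose89}. Feedbacks defined by a least norm problem are in the spirit of the Gramian method \cite{Kom97}.

\subsection{Main results}
The parameter $\lambda$ and a threshold $K_0$, which depend only on $\Omega$, $\Sigma$ and $k$, are fixed in Section \ref{sec2}. In both theorems, $K\ge K_0$.

\begin{thm}[Existence]\label{thmex}
Let $\sigma_0\in\R$, and let $v_0\in H^k(\Omega)$ be divergence free and tangent to $\partial\Omega$. Then the closed loop system has a solution on $[0,\infty)$ with $\sigma(0)=\sigma_0$ and $\Pi u(0)=v_0$. If $\sigma_0=0$, then $u(0)=v_0$. Moreover, every solution on a bounded interval $[0,T)$ extends to $[0,\infty)$.
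\end{thm}

\begin{rem}
The initial vorticity and circulations are arbitrary. As in \cite{Cor99}, the normal velocity is set by the feedback, also at $t=0$. We prove that, for a given transporting field $b$, the inflow condition determines the evolution uniquely (Proposition \ref{decayprop}). We do not prove uniqueness for the nonlinear closed loop system. As is customary for continuous feedbacks, stability is proved for all of its solutions.
\end{rem}

\begin{thm}[Stabilization]\label{thmstab}
There is $C=C(\Omega,\Sigma,k,K)$ such that every solution of the closed loop system satisfies
\begin{equation}\label{decay}
\|u(t)\|_{H^k(\Omega)}\le\frac{C\,\|u(0)\|_{H^k(\Omega)}}{1+t\,\|u(0)\|_{H^k(\Omega)}}
\end{equation}
on its interval of definition.
\end{thm}

\begin{rem}
Neither the assumption on $\Sigma$ nor the power of $t$ can be improved, by any control. On a boundary component that does not meet $\Sigma$, \eqref{constraint} shows that the integral of $|\omega\cdot n|$ is conserved. Next, let $u(0)=\epsilon v_0$ with $\curl v_0(x_0)\ne0$ at some $x_0\in\Omega$. Suppose that $\|u(t)\|_{H^k}\le C\min\{\epsilon,t^{-q}\}$ with $q>1$ and $C$ independent of $\epsilon$. Then $\int_0^\infty\|u\|_{C^1}dt=\mathcal O(\epsilon^{1-1/q})$. For small $\epsilon$, the particle starting at $x_0$ never reaches $\partial\Omega$ and its vorticity stays bounded away from zero. This contradicts the decay.
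\end{rem}

\section{Stabilization}\label{sec2}
This section contains the proof of Theorem \ref{thmstab}. We first construct $U$ and $\varphi$ and study the target system with a given transporting field. We then insert the feedback.

\subsection{Linear model}
\begin{lem}\label{flowlem}
There are $\delta>0$ and smooth maps $U:\R\times\R^3\to\R^3$ and $\varphi:\R\times\R^3\to\R$, which are $1$-periodic in $\sigma$ and vanish for large $|x|$, such that:
\begin{enumerate}
\item[i)] $U(\sigma,\cdot)$ is the gradient of a harmonic function in $\Omega$, and $g=U\cdot n$ vanishes on $\partial\Omega\setminus\Sigma$;
\item[ii)] for every interval $J$ of length $\delta$, there are disjoint compact sets $\Gamma^\pm\subset\partial\Omega$ that contain $\{\pm g(\sigma,\cdot)>0\}$ for all $\sigma\in J$;
\item[iii)] $\partial_\sigma\varphi+U\cdot\nabla\varphi\le-2$ on $\R\times\overline\Omega$;
\item[iv)] $U(0,\cdot)=0$.
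\end{enumerate}
\end{lem}

\begin{proof}
Call $Y\in C_c^\infty(\R^3;\R^3)$ a \emph{potential field} if it is the gradient of a harmonic function in $\Omega$ and $Y\cdot n=0$ on $\partial\Omega\setminus\Sigma$. Call it \emph{separated} if, in addition, the sets $\{Y\cdot n>0\}$ and $\{Y\cdot n<0\}$ have disjoint closures.

\textbf{Step 1 - Separation:} We claim that every potential field $Y$ is a uniform limit of separated ones. Let $\gamma=Y\cdot n$. We may assume $\gamma\not\equiv0$. Take a smooth $\eta:\R\to[0,1]$ that vanishes near $0$ and equals $1$ outside $[-1,1]$. The positive and negative parts of $\gamma\,\eta(\gamma/\epsilon)$ are smooth, have disjoint supports in $\Sigma$, and are bounded in $C^1$ as $\epsilon\to0$. Multiplying the negative part by a constant that tends to $1$, we obtain a function $\gamma_\epsilon$ of mean zero. It tends to $\gamma$ uniformly, hence in $W^{3/4,4}(\partial\Omega)$ by interpolation.

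Let $\theta_\epsilon$ be harmonic with $\partial_n\theta_\epsilon=\gamma_\epsilon$. The $W^{2,4}$ estimate for the Neumann problem gives $\nabla\theta_\epsilon\to Y$ uniformly in $\overline\Omega$. Extend $\nabla\theta_\epsilon-Y$ to a field in $C_c^\infty(\R^3)$ with at most twice its supremum norm, and add $Y$. This proves the claim.

\textbf{Step 2 - The flow:} We use the following result of Glass \cite[Section 2]{Gla00}, which is where the assumption on $\Sigma$ enters. For each $x_0\in\overline\Omega$ there is $Y\in C_c^\infty([0,1]\times\R^3;\R^3)$ such that every $Y(s,\cdot)$ is a potential field and the trajectory of $Y$ starting at $x_0$ is outside $\overline\Omega$ at some time.

By Step 1, $Y$ can be approximated in $L^1(0,1;L^\infty(\R^3))$ by finite sums
\begin{equation}\label{sums}
\sum_j c_j(s)Y_j(x),
\end{equation}
where the $Y_j$ are separated and the $c_j\ge0$ are smooth with disjoint compact supports in $(0,1)$. By Gronwall's lemma, applied with the Lipschitz constant of $Y$, a good enough approximation still carries $x_0$ out of $\overline\Omega$. It then does the same for a neighborhood of $x_0$. If we run it forward and then backward, every point returns to its initial position.

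Cover $\overline\Omega$ by finitely many such neighborhoods, concatenate the round trips, rescale the total duration to $1$, and extend periodically. The resulting field $U$ has the form \eqref{sums} on $[0,1]$. So i) and iv) hold, and ii) holds if $\delta$ is smaller than the gaps between the supports in time. Every trajectory of $U$ is outside $\overline\Omega$ at some time in each interval $[l,l+1]$, $l\in\mathbb Z$.

\textbf{Step 3 - The weight:} Let $X(\sigma,\sigma_0,x)$ be the position at time $\sigma$ of the trajectory of $U$ that is at $x$ at time $\sigma_0$. Fix $(\sigma_0,x_0)\in[0,1]\times\overline\Omega$. There are a ball $Q$ centered at $x_0$ and a nonempty open interval $J_0\Subset(-\infty,\sigma_0)$ such that $X(\sigma,\sigma_0,Q)\cap\overline\Omega=\emptyset$ for $\sigma\in J_0$. Take $0\le\xi\in C_c^\infty(Q)$ with $\xi(x_0)>0$. Take $\ell\in C_c^\infty(\R)$ with $\ell'\le0$ outside $J_0$ and $\ell'(\sigma_0)<0$. The derivative of $\ell(\sigma)\xi(X(\sigma_0,\sigma,x))$ along $\partial_\sigma+U\cdot\nabla$ is $\ell'(\sigma)\xi(X(\sigma_0,\sigma,x))$. This is nonpositive on $\R\times\overline\Omega$ and negative at $(\sigma_0,x_0)$. Both properties survive summation over integer translates in $\sigma$. By compactness, a large multiple of a finite sum of such functions satisfies iii).
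\end{proof}

For fixed $\lambda$, the norms $\|\cdot\|_\sigma$ are equivalent to $\|\cdot\|_H$, uniformly in $\sigma$. The transformation \eqref{transform} is invertible in the following sense.

\begin{lem}\label{invlem}
We have $E_\sigma u=E_\sigma\Pi u$ and $\Pi E_\sigma u=\Pi u$, and
\[
C^{-1}\|\Pi u\|_{H^k(\Omega)}\le\|E_\sigma u\|_\sigma\le C\|\Pi u\|_{H^k(\Omega)} .
\]
The operators $P_\sigma$ and $E_\sigma$ are continuous in $\sigma$ for the operator norm.
\end{lem}

\begin{proof}
The identities hold because $\tilde u-\widetilde{\Pi u}$ and $\tilde u-P_\sigma\tilde u$ belong to $N$. The inequalities follow from them and the boundedness of $\Pi$ and of the extension. Finally, $z=y-P_\sigma y$ is the solution in $N$ of $(z,\cdot)_\sigma=(y,\cdot)_\sigma$ on $N$, and these forms are uniformly coercive and continuous in $\sigma$.
\end{proof}

We now introduce the target system. By Lemma \ref{flowlem} iii), there is a function $0\le\beta\in C_b^\infty(\R^3)$ that vanishes in a neighborhood of $\overline\Omega$ and satisfies
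\begin{equation}\label{beta}
\partial_\sigma\varphi+U\cdot\nabla\varphi-2\beta\le-1\quad\text{on }\R\times\R^3 .
\end{equation}
Let $M(t)\ge0$ and $a(t)\in H$ be bounded measurable functions on a compact interval, with $a\cdot n=0$ on $\partial\Omega$. Let $\dot\sigma=M$ and $b=MU(\sigma,\cdot)+a$. We define
\[
Ly=b\cdot\nabla y+M\sum_jy_j\nabla U_j+\mathbb P\Big(\sum_jy_j\nabla a_j\Big)+\lambda M\beta y,
\]
where $\mathbb P$ is the Leray projection on $\R^3$. The curl of $\sum_jy_j\nabla a_j$ is $\sum_j\nabla y_j\times\nabla a_j$, and $H^{k-1}$ is an algebra. Therefore the third term has $H$ norm at most $C\|a\|_H\|y\|_H$, and $L-b\cdot\nabla$ is bounded on $H$. From $b\cdot\nabla y+\sum_jy_j\nabla b_j=\curl y\times b+\nabla(b\cdot y)$ we get
\begin{equation}\label{lamb}
Ly=\curl y\times b+\lambda M\beta y+\text{a gradient on }\R^3 .
\end{equation}

The target system is $y_t+Ly=0$ on $\R^3$. Since $k>5/2$, the standard theory of transport equations \cite[Chapter 3]{BCD11} shows that it has a unique solution in $C_t(H)$ for each datum in $H$, forward and backward in time. We write $y(t')=S(t',t)y(t)$.

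\begin{lem}\label{targetlem}
There are $\lambda\ge1$ and $C_1>0$ such that, if
\begin{equation}\label{adm}
C_1\|a(t)\|_H\le M(t)\quad\text{for a.e.\ }t,
\end{equation}
then for $t\le t'$ and $y,z\in H$,
\begin{gather}
\|S(t',t)y\|_{\sigma(t')}\le e^{-(\sigma(t')-\sigma(t))}\|y\|_{\sigma(t)},\label{contr}\\
\big|(S(t',t)y,S(t',t)z)_{\sigma(t')}-(y,z)_{\sigma(t)}\big|\le C(t'-t)\|y\|_H\|z\|_H,\qquad\|S(t,t')y\|_H\le C\|y\|_H.\label{almost}
\end{gather}
The constant $C$ depends on the coefficients only through upper bounds for $M$ and for the length of the interval.
\end{lem}

\begin{proof}
Let $y$ be a solution. For $|\alpha|\le k$,
\begin{equation}\label{diffeq}
(\partial_t+b\cdot\nabla)\partial^\alpha y=-\lambda M\beta\,\partial^\alpha y-MA_\alpha-B_\alpha,
\end{equation}
where
\[
A_\alpha=[\partial^\alpha,U\cdot\nabla]y+\lambda[\partial^\alpha,\beta]y+\partial^\alpha\sum_jy_j\nabla U_j,\qquad
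B_\alpha=[\partial^\alpha,a\cdot\nabla]y+\partial^\alpha\mathbb P\sum_jy_j\nabla a_j .
\]
The commutator $[\partial^\alpha,\beta]$ has order $|\alpha|-1$. Hence we have the pointwise bound
\[
\lambda^{-|\alpha|}|A_\alpha|\le C\sum_{|\gamma|\le k}\lambda^{-|\gamma|}|\partial^\gamma y|
\]
with $C$ independent of $\lambda\ge1$. The usual commutator estimate gives $\|B_\alpha\|_{L^2}\le C\|a\|_H\|y\|_H$. Multiply \eqref{diffeq} by $2\lambda^{-2|\alpha|}e^{\lambda\varphi}\partial^\alpha y$, integrate and sum. This is legitimate because $b$ is Lipschitz in $x$ and the right hand side of \eqref{diffeq} is in $L^2$. Using \eqref{beta}, we obtain
\[
\frac{d}{dt}\|y\|_{\sigma}^2\le\big(-(\lambda-C_0)M+C(\lambda)\|a\|_H\big)\|y\|_\sigma^2,
\]
where $C_0\ge0$ does not depend on $\lambda$. The choice $\lambda=C_0+3$, $C_1=C(\lambda)$ gives \eqref{contr}. For two solutions, the same computation gives $|\frac d{dt}(y,z)_\sigma|\le CM\|y\|_H\|z\|_H$, which implies \eqref{almost}.
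\end{proof}

From now on $\lambda$ is fixed, and we call $(M,\sigma,a)$ \emph{admissible} if it is as above and satisfies \eqref{adm}. The \emph{modified target system} is
\begin{equation}\label{modtarget}
\begin{cases}
w_t+Lw=f,\qquad \Pi f=0,\\
w(t)=P_{\sigma(t)}w(t)\quad\text{for all }t,\\
w\text{ satisfies the inflow condition for }b .
\end{cases}
\end{equation}
Solutions are taken bounded and weakly continuous with values in $H$. The residual $f$ is not given: it is the distribution defined by the first equation. Since $L-b\cdot\nabla$ is bounded, \eqref{weaklaw} means that $\chi f\in L^2(I;H)$.

Fix admissible coefficients, an interval $I$, and disjoint compact sets $\Gamma^\pm\subset\partial\Omega$ that contain $\{\pm b(t)\cdot n>0\}$ for a.e.\ $t\in I$. Let $B>0$ be an upper bound for $|b|$, and put
\[
G_h^\pm=\{x\in\R^3\,|\,\dist(x,\Gamma^\pm)<2Bh\}.
\]
We always take $h$ so small that $\beta=0$ on $G_h^\pm$. We denote by $\rho$ the signed distance to $\partial\Omega$, which is negative in $\Omega$.

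\begin{lem}\label{kelvin}
Let $[t,t+h]\subset I$. Let $z$ be bounded and weakly continuous in $H$ on this interval, with $\Pi(z_t+Lz)=0$. Assume one of the following:
\begin{enumerate}
\item[i)] $z_t+Lz=0$ in $G_h^-$, and $z(t)=0$;
\item[ii)] $z_t+Lz=0$ in $G_h^+$, $z(t+h)\in N$, and $\curl z(t+h)=0$ in $G_h^+$.
\end{enumerate}
Then $z(\tau)\in N$ for all $\tau\in[t,t+h]$.
\end{lem}

\begin{proof}
Assume i). By \eqref{lamb}, $\xi=\curl z$ solves
\[
\xi_t+b\cdot\nabla\xi=\xi\cdot\nabla b-(\dive b)\,\xi\quad\text{in }\Omega\cup G_h^- .
\]
In this set, $\xi$ is continuous and locally of class $H^1$ in $(t,x)$. So the equation can be integrated along the trajectories of $b$.

A trajectory can enter $\Omega$ only at a point of $\Gamma^-$. Indeed, near any other boundary point we have $b\cdot n\ge0$ on $\partial\Omega$, hence $b\cdot\nabla\rho\ge-C|\rho|$, and Gronwall's lemma prevents $\rho$ from passing from zero to negative values. Therefore a trajectory that is in $\Omega$ at time $\tau$ stays in $\Omega\cup G_h^-$ during $[t,\tau]$. It follows that $\xi(\tau)=0$ in $\Omega$. By \eqref{lamb}, $\Pi Lz=0$. So $\Pi z$ is constant in time, and it is zero at time $t$.

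In case ii), we reverse time. A trajectory can leave $\Omega$ only at a point of $\Gamma^+$, and the same argument applies.
\end{proof}

We will also use the following deformation of $\Omega$. Given a neighborhood $O$ of $\Gamma^+$, choose $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$, equal to $1$ near $\Gamma^+$, and supported where $\rho$ is smooth. Let $\Psi_s$ be the flow of $-\zeta\nabla\rho$. It is the identity outside $\supp\zeta$. For small $s>0$,
\begin{equation}\label{push}
\Psi_s(\Omega)\subset\Omega,\qquad\Psi_s\big(\{\dist(\cdot,\Gamma^+)<s\}\big)\subset\Omega,\qquad\Psi_s(\overline\Omega)\cap\Gamma^+=\emptyset .
\end{equation}
This is because $\rho$ is nonincreasing along the flow, and decreases at unit speed near $\Gamma^+$.

\begin{lem}\label{steplem}
Let $w$ solve \eqref{modtarget}, with \eqref{weaklaw} valid on $I$. Then $w\in C(I;H)$. Moreover, there are $h_0>0$ and $\chi_1\in C_b^\infty(\R^3)$ vanishing near $\Gamma^+$ such that, whenever $[t,t+h]\subset I$ and $h\le h_0$,
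\begin{equation}\label{onestep}
w(t+h)=P_{\sigma(t+h)}S(t+h,t)\big(w(t)+e\big),\qquad e\in N,\qquad\|e\|_H^2\le Ch\int_t^{t+h}\|\chi_1f\|_H^2\,d\tau .
\end{equation}
Here $h_0$, $\chi_1$ and $C$ depend only on $\Gamma^\pm$ and an upper bound for $M$.
\end{lem}

\begin{proof}
Take $O$ with $\overline O\cap\Gamma^-=\emptyset$, and put $\Omega'=\Psi_s(\Omega)$ for a fixed small $s$. This is a smooth connected domain, $\overline{\Omega'}$ does not meet $\Gamma^+$, and $\Omega\setminus\Omega'\subset\supp\zeta$. Choose $\chi\in C_b^\infty$ that vanishes near $\supp\zeta$ and equals $1$ near $\Gamma^-$. Then choose $\chi_1\in C_b^\infty$ that vanishes near $\Gamma^+$ and equals $1$ on $\Omega'\cup\supp\chi$.

Since $\Pi f=0$ and $\chi_1f\in L^2(I;H)$, we have $f=\nabla q$ in $\Omega'$, where $q\in L^2(I;H^{k+1}(\Omega'))$ has mean zero. Extend $q$ to $\R^3$ by a bounded extension operator and set
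\[
F=\chi f+q\nabla\chi .
\]
Then $\|F\|_H\le C\|\chi_1f\|_H$. In $\Omega$ we have $F=\nabla(\chi q)$, so $F\in L^2(I;N)$. Moreover, $F=f$ in a fixed neighborhood of $\Gamma^-$, and $F=0$ in a fixed neighborhood of $\Gamma^+$.

Let $y\in C([t,t+h];H)$ solve $y_t+Ly=F$ with $y(t)=w(t)$. For small $h$, Lemma \ref{kelvin} i) applies to $w-y$. Hence $w(\tau)=P_{\sigma(\tau)}y(\tau)$ on $[t,t+h]$, and $w$ is continuous. Duhamel's formula now gives \eqref{onestep} with
\[
e=\int_t^{t+h}S(t,\tau)F(\tau)\,d\tau .
\]
The integrand belongs to $N$ by Lemma \ref{kelvin} ii). The bound on $e$ follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{prop}\label{decayprop}
For admissible coefficients, \eqref{modtarget} has at most one solution with a given initial value. Every solution is continuous in $H$ and satisfies
\begin{equation}\label{lindecay}
\|w(t')\|_{\sigma(t')}\le e^{-(\sigma(t')-\sigma(t))}\|w(t)\|_{\sigma(t)},\qquad t\le t'.
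\end{equation}
\end{prop}

\begin{proof}
It is enough to work in one of the intervals $I$. Divide $[t,t']$ by points $t_i$ into steps of length $h$. In \eqref{onestep}, the term $e=e_i$ is orthogonal to $w(t_i)$. So \eqref{contr} gives
\[
e^{2\sigma(t_{i+1})}\|w(t_{i+1})\|_{\sigma(t_{i+1})}^2\le e^{2\sigma(t_i)}\Big(\|w(t_i)\|_{\sigma(t_i)}^2+\|e_i\|_{\sigma(t_i)}^2\Big).
\]
Since $\sum_i\|e_i\|_H^2\le Ch\|\chi_1f\|_{L^2(I;H)}^2$, we obtain \eqref{lindecay} by summing and letting $h\to0$.

Given two solutions, take a common refinement of their subdivisions and subtract the two identities \eqref{onestep}. The same computation proves \eqref{lindecay} for their difference. This gives uniqueness.
\end{proof}

\begin{rem}
In \cite{OB19} the residual lowers the decay rate. Here \eqref{lindecay} has the same rate as \eqref{contr}, because the residual is orthogonal to the state.
\end{rem}

\subsection{Nonlinear model}\label{nonlin}
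We choose $K_0$ so that
\begin{equation}\label{K0}
C_1\|\widetilde{\Pi y}\|_H\le K_0\|y\|_\sigma\quad\text{for all }y\in H,\ \sigma\in\R,
\end{equation}
and we take $K\ge K_0$. Let $(u,\sigma)$ solve the closed loop system, and set
\begin{equation}\label{closed}
w=E_\sigma u,\qquad V=\|w\|_\sigma,\qquad M=KV,\qquad a=\widetilde{\Pi w}.
\end{equation}
These coefficients are admissible by \eqref{K0}. The field $u-\Pi u$ is a harmonic gradient with normal trace $Mg$. Therefore
\begin{equation}\label{ufromw}
u=\Pi w+MU(\sigma,\cdot)=b\quad\text{in }\Omega .
\end{equation}
The momentum equation in \eqref{euler} is equivalent to $\partial_t\Pi u+\Pi(\curl u\times u)=0$. Since $\Pi u=\Pi w$, and $\curl u=\curl w$ in $\Omega$, identity \eqref{lamb} turns it into $\Pi(w_t+Lw)=0$. Thus $w$ solves \eqref{modtarget}. Conversely, if $w$ solves \eqref{modtarget} with $M=K\|w\|_\sigma$ and $a=\widetilde{\Pi w}$, then \eqref{ufromw} defines a solution of the closed loop system.

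Put $s(t)=\sigma(t)-\sigma(0)$, so that $\dot s=KV$. By \eqref{lindecay}, the function $Ve^s$ is nonincreasing. If $V(0)=0$, then $u\equiv0$. Otherwise,
\[
e^{s(t)}-1=\int_0^tKV(\tau)e^{s(\tau)}d\tau\ge KtV(t)e^{s(t)} .
\]
It follows that $KtV(t)\le1-e^{-s(t)}\le1-V(t)/V(0)$, that is,
\[
V(t)\le\frac{V(0)}{1+KtV(0)} .
\]
By Lemma \ref{invlem} and \eqref{ufromw}, $V(t)$ is comparable to $\|u(t)\|_{H^k(\Omega)}$. This proves Theorem \ref{thmstab}.

\section{Existence of solutions}\label{sec3}
We now prove Theorem \ref{thmex}. By Section \ref{nonlin}, it suffices to solve the modified target system. We do this first for given coefficients and then for the coefficients \eqref{closed}.

\subsection{Linear model}
We alternate between following the target system and projecting, as in the catching-up scheme of Moreau \cite{Mor77}. Each projection removes an element $r$ of $N$, and so dissipates the energy $\|r\|_\sigma^2$. The next lemma shows that this dissipation controls the residual away from the outflow. Its proof uses one-sided translations, a device from the regularity theory of Savar\'e \cite{Sav98}. We keep the notation introduced before Lemma \ref{kelvin}.

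\begin{lem}\label{reslem}
Let $\chi\in C_b^\infty(\R^3)$ vanish near $\Gamma^+$. Let $[t,t+h]\subset I$, let $w\in H$ satisfy $P_{\sigma(t)}w=w$, and put
\[
y=S(t+h,t)w,\qquad r=y-P_{\sigma(t+h)}y .
\]
If $h$ is small enough, then
\begin{equation}\label{resest}
\|\chi r\|_H\le C\big(\sqrt h\,\|r\|_H+h\|w\|_H\big).
\end{equation}
The constant $C$ and the threshold for $h$ depend only on $\chi$, $\Gamma^\pm$ and an upper bound for $M$.
\end{lem}

\begin{proof}
In this proof, $(\cdot,\cdot)$ and $\|\cdot\|$ refer to the inner product with parameter $\sigma(t+h)$. By the Riesz theorem, there is $m\in N$ with
\begin{equation}\label{riesz}
(m,z)=(\chi r,\chi z)\quad\text{for all }z\in N,
\end{equation}
and $\|m\|\le C\|\chi r\|$. Construct $\Psi_s$ from a neighborhood $O$ of $\Gamma^+$ that does not meet $\supp\chi$. Take $s=2Bh$ and define
\[
m_h=(D\Psi_s)^{\mathsf T}\,m\circ\Psi_s .
\]
If $m=\nabla q$ in $\Omega$, then $m_h=\nabla(q\circ\Psi_s)$ in $\Psi_s^{-1}(\Omega)$. By \eqref{push}, this set contains $\Omega\cup G_h^+$. Hence $m_h\in N$, and Lemma \ref{kelvin} ii) gives $S(t,t+h)m_h\in N$. This last field is orthogonal to $w$ for $(\cdot,\cdot)_{\sigma(t)}$. So \eqref{almost} yields
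\begin{equation}\label{first}
|(m_h,r)|=|(m_h,y)|\le Ch\|m\|\,\|w\| .
\end{equation}

As a function of $s$, the field $(D\Psi_s)^{\mathsf T}m\circ\Psi_s$ solves a transport equation with smooth compactly supported coefficients. Its energy estimate gives $\|m_h\|^2\le(1+Ch)\|m\|^2$. Moreover, $m_h-m$ belongs to $N$ and is supported in $O$, so $(m,m_h-m)=0$ by \eqref{riesz}. Therefore
\begin{equation}\label{second}
\|m_h-m\|^2=\|m_h\|^2-\|m\|^2\le Ch\|m\|^2 .
\end{equation}
Finally, we take $z=r$ in \eqref{riesz} and use \eqref{first} and \eqref{second}:
\[
\|\chi r\|^2=(m-m_h,r)+(m_h,r)\le C\big(\sqrt h\,\|r\|+h\|w\|\big)\|\chi r\| .\qedhere
\]
\end{proof}

\begin{prop}\label{linprop}
Let $(M,\sigma,a)$ be admissible on $[0,T]$, and let $w_0=P_{\sigma(0)}w_0\in H$.
\begin{enumerate}
\item[i)] System \eqref{modtarget} has a unique solution $w\in C([0,T];H)$ with $w(0)=w_0$.
\item[ii)] Suppose that $\sigma([0,T])$ lies in an interval $J$ of length $\delta$. Divide $[0,T]$ into equal steps by the points $t_i=ih$, and define
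\begin{equation}\label{scheme}
w_{i+1}=P_{\sigma(t_{i+1})}S(t_{i+1},t_i)w_i .
\end{equation}
Then $\|w(t_i)-w_i\|_H\le C\sqrt h\,\|w_0\|_H$ for small $h$. The constant $C$ and the threshold for $h$ depend only on $J$ and upper bounds for $M$ and $T$.
\end{enumerate}
\end{prop}

\begin{proof}
Solutions can be concatenated, so we may assume the hypothesis of ii) throughout. Let $\Gamma^\pm$ be the sets given by Lemma \ref{flowlem} ii). They contain $\{\pm b\cdot n>0\}$, because $b\cdot n=Mg$.

\textbf{Step 1 - Dissipation:} Put $r_{i+1}=S(t_{i+1},t_i)w_i-w_{i+1}\in N$. By orthogonality and \eqref{contr},
\[
\|w_{i+1}\|_{\sigma(t_{i+1})}^2+\|r_{i+1}\|_{\sigma(t_{i+1})}^2\le\|w_i\|_{\sigma(t_i)}^2 .
\]
Thus $\max_i\|w_i\|_H^2+\sum_i\|r_i\|_H^2\le C\|w_0\|_H^2$. For each $\chi\in C_b^\infty$ that vanishes near $\Gamma^+$, Lemma \ref{reslem} now gives, for small $h$,
\begin{equation}\label{sumres}
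\frac1h\sum_i\|\chi r_i\|_H^2\le C\|w_0\|_H^2 .
\end{equation}

\textbf{Step 2 - Passage to the limit:} Let $y^h(t)=S(t,t_i)w_i$ for $t_i\le t<t_{i+1}$. Then
\begin{equation}\label{yh}
y^h_t+Ly^h=-\sum_ir_i\,\delta_{t_i}\quad\text{on }(0,T),
\end{equation}
where $\delta_{t_i}$ is the Dirac mass at $t_i$. Since $\Pi r_i=0$, the functions $\Pi y^h$ are uniformly Lipschitz with values in $H^{k-1}(\Omega)$. They are also bounded in $H^k(\Omega)$. Along a subsequence, they converge in $C([0,T];H^{k-1}(\Omega))$ to some $v$. Set $w(t)=E_{\sigma(t)}v(t)$. This function is bounded and weakly continuous in $H$, and $w(0)=w_0$.

We have $w_i=E_{\sigma(t_i)}\Pi y^h(t_i)$, and $\|y^h(t)-w_i\|_{H^{k-1}}\le Ch\|w_0\|_H$ on $[t_i,t_{i+1})$. By Lemma \ref{invlem}, $y^h(t)\rightharpoonup w(t)$ in $H$ for each $t$. Hence the right hand side of \eqref{yh} tends to $f=w_t+Lw$ in distributions, and $\Pi f=0$. For $\psi\in C_c^\infty((0,T);H)$, estimate \eqref{sumres} gives
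\[
\Big|\sum_i(\chi r_i,\psi(t_i))_H\Big|\le C\|w_0\|_H\Big(\sum_ih\|\psi(t_i)\|_H^2\Big)^{1/2}.
\]
Letting $h\to0$, we conclude that
\begin{equation}\label{fbound}
\|\chi f\|_{L^2(0,T;H)}\le C\|w_0\|_H .
\end{equation}
So the inflow condition holds and $w$ solves \eqref{modtarget}. Continuity and uniqueness follow from Proposition \ref{decayprop}.

\textbf{Step 3 - Error estimate:} Let $z_i=w(t_i)-w_i$. By \eqref{onestep} and \eqref{scheme},
\[
z_{i+1}=P_{\sigma(t_{i+1})}S(t_{i+1},t_i)(z_i+e_i),
\]
and $e_i\in N$ is orthogonal to $z_i$. Hence $\|z_{i+1}\|_{\sigma(t_{i+1})}^2\le\|z_i\|_{\sigma(t_i)}^2+\|e_i\|_{\sigma(t_i)}^2$. Summing and using \eqref{fbound} with $\chi=\chi_1$, we get $\|z_i\|_H^2\le Ch\|w_0\|_H^2$.
\end{proof}

\subsection{Nonlinear model}
The gain $M=K\|w\|_\sigma$ does not pass to weak limits, so we need strong convergence. We will get it from the error estimate above and the following property of the target system.

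\begin{lem}\label{contlem}
Let $(M_\nu,\sigma_\nu,a_\nu)$ and $(M,\sigma,a)$ be admissible on $[0,T]$, with $M_\nu$ uniformly bounded. Suppose that $M_\nu\to M$ a.e., $\sigma_\nu\to\sigma$ uniformly, and $a_\nu\to a$ in $L^1(0,T;H^{k-1})$. Then the corresponding solution operators satisfy, for $y_0\in H$ and $t\le t'$,
\[
\limsup_{\nu\to\infty}\|S_\nu(t',t)y_0-S(t',t)y_0\|_H\le C\|y_0\|_H\limsup_{\nu\to\infty}\int_t^{t'}\|a_\nu-a\|_H\,d\tau ,
\]
where $C$ depends only on $T$ and the bound for $M_\nu$.
\end{lem}

\begin{proof}
Let $y_\nu$ and $y$ be the two solutions. Let $Z_\nu$ and $Z$ collect their spatial derivatives of order at most $k$. We write \eqref{diffeq} as $(\partial_t+b_\nu\cdot\nabla)Z_\nu=R_\nu$ and $(\partial_t+b\cdot\nabla)Z=R$. The bounds in the proof of Lemma \ref{targetlem} give
\[
\|R_\nu-R\|_{L^2}\le C\|y_\nu-y\|_H+C\big(|M_\nu-M|+|\sigma_\nu-\sigma|+\|a_\nu-a\|_H\big)\|y_0\|_H .
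\]
Let $\hat Z_\nu$ solve $(\partial_t+b_\nu\cdot\nabla)\hat Z_\nu=R$ with $\hat Z_\nu(t)=Z(t)$. The fields $b_\nu$ are uniformly Lipschitz in $x$ and converge to $b$ in $L^1(0,T;L^\infty)$. So their flows converge uniformly, with Jacobians bounded above and below. The formula along characteristics shows that $\hat Z_\nu\to Z$ in $C([t,t'];L^2)$. Indeed, this is clear for continuous compactly supported data and sources, and it follows in general by density. On the other hand,
\[
\|(Z_\nu-\hat Z_\nu)(\tau)\|_{L^2}\le C\int_t^\tau\|R_\nu-R\|_{L^2}\,d\tau' .
\]
Gronwall's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmex}]
Put $w_0=E_{\sigma_0}v_0$ and $V_0=\|w_0\|_{\sigma_0}$. If $V_0=0$, we take $u=0$ and $\sigma=\sigma_0$. Otherwise, let $T=\delta/(KV_0)$.

\textbf{Step 1 - Delayed feedback:} For an integer $\nu\ge1$, set $w_\nu=w_0$ and $\sigma_\nu=\sigma_0$ for $t\le0$, and write $V_\nu=\|w_\nu\|_{\sigma_\nu}$. For $t\ge0$, let $w_\nu$ solve \eqref{modtarget} with
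\[
M_\nu(t)=KV_\nu(t-1/\nu),\qquad\dot\sigma_\nu=M_\nu,\qquad a_\nu(t)=\widetilde{\Pi w_\nu}(t-1/\nu).
\]
These coefficients are admissible by \eqref{K0}. So Proposition \ref{linprop} defines $w_\nu$ on successive intervals of length $1/\nu$. By \eqref{lindecay}, $M_\nu$ is nonincreasing and at most $KV_0$. In particular, $\sigma_\nu([0,T])\subset[\sigma_0,\sigma_0+\delta]$.

The functions $\Pi w_\nu$ are bounded in $H^k(\Omega)$ and uniformly Lipschitz in $H^{k-1}(\Omega)$. By the theorems of Helly and Arzel\`a-Ascoli, we may pass to a subsequence such that $M_\nu\to M$ pointwise, $\sigma_\nu\to\sigma$ uniformly, and $a_\nu\to a$ in $C([0,T];H^{k-1})$. Then $a_\nu(t)\rightharpoonup a(t)$ in $H$ for each $t$, and $(M,\sigma,a)$ is admissible. Let $w\in C([0,T];H)$ be the solution of \eqref{modtarget} with these limit coefficients and $w(0)=w_0$.

\textbf{Step 2 - Strong convergence:} We show that the bounded measurable function
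\[
D(t)=\limsup_{\nu\to\infty}\|w_\nu(t)-w(t)\|_H
\]
vanishes. Put $\bar a=\widetilde{\Pi w}$. The continuity of $w$ and Fatou's lemma give, for $t<t'$,
\[
\limsup_{\nu\to\infty}\int_t^{t'}\|a_\nu-\bar a\|_H\,d\tau\le C\int_t^{t'}D\,d\tau .
\]
By weak lower semicontinuity, the same bound holds for $\int_t^{t'}\|a-\bar a\|_H\,d\tau$. Consequently,
\begin{equation}\label{aD}
\limsup_{\nu\to\infty}\int_t^{t'}\|a_\nu-a\|_H\,d\tau\le C\int_t^{t'}D\,d\tau .
\end{equation}

Fix $t\in(0,T]$ and divide $[0,t]$ into steps of length $h$. Let $w_{\nu,i}$ and $w_i$ be given by \eqref{scheme} for the two sets of coefficients, both starting from $w_0$. With the obvious abbreviations for one step,
\[
w_{\nu,i+1}-w_{i+1}=P_{\sigma_\nu}S_\nu(w_{\nu,i}-w_i)+P_{\sigma_\nu}(S_\nu-S)w_i+(P_{\sigma_\nu}-P_\sigma)Sw_i .
\]
We estimate the first term by \eqref{contr}, and the second by Lemma \ref{contlem} and \eqref{aD}. The third tends to zero by Lemma \ref{invlem}. The ratio of the norms $\|\cdot\|_{\sigma_\nu(t_i)}$ and $\|\cdot\|_{\sigma(t_i)}$ tends to $1$ uniformly. So the numbers $D_i=\limsup_\nu\|w_{\nu,i}-w_i\|_{\sigma(t_i)}$ satisfy
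\[
D_0=0,\qquad D_{i+1}\le D_i+C\int_{t_i}^{t_{i+1}}D\,d\tau,
\]
with $C$ independent of $h$ and $t$. Proposition \ref{linprop} ii) holds uniformly in $\nu$. Therefore
\[
D(t)\le C\sqrt h+C\int_0^tD\,d\tau .
\]
We let $h\to0$ and apply Gronwall's lemma to get $D\equiv0$.

It follows that $w_\nu\to w$ in $L^1(0,T;H)$, and the same is true for the delayed functions. Hence $a=\widetilde{\Pi w}$ and $M=K\|w\|_\sigma$ a.e. By Section \ref{nonlin}, formula \eqref{ufromw} gives a solution of the closed loop system on $[0,T]$ with $\Pi u(0)=v_0$. If $\sigma_0=0$, then $u(0)=v_0$ by Lemma \ref{flowlem} iv).

\textbf{Step 3 - Global solutions:} The function $V=\|w\|_\sigma$ is nonincreasing. So the construction can be repeated on intervals of length at least $T$, and this gives a solution on $[0,\infty)$.

Finally, consider any solution on a bounded interval $[0,T')$. Its coefficients \eqref{closed} are bounded by \eqref{lindecay}, so they are admissible on $[0,T']$. Proposition \ref{linprop} gives a solution of \eqref{modtarget} on the closed interval $[0,T']$. By uniqueness, it agrees with $w$ on $[0,T')$. Thus the solution of the closed loop system extends to $t=T'$, and we continue it from there.
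\end{proof}

\section{Using a static controller}\label{sec4}
The variable $\sigma$ serves only to run through a family of potential flows. It can be removed when one such flow is enough. This answers Problem \ref{prob2} in the following case.

\begin{thm}\label{thmstatic}
Suppose that there is a harmonic function $\theta\in C^\infty(\overline\Omega)$ with $\partial_n\theta=0$ on $\partial\Omega\setminus\Sigma$ and $\nabla\theta\ne0$ everywhere in $\overline\Omega$. Then $U$ and $\varphi$ can be chosen independent of $\sigma$, so that \eqref{law1}--\eqref{law2} is a static feedback. With this choice, and for $K$ large enough, the following holds. For every divergence free $v_0\in H^k(\Omega)$ tangent to $\partial\Omega$, there is a global solution with $\Pi u(0)=v_0$. Every solution extends to $[0,\infty)$ and satisfies \eqref{decay}.
\end{thm}

\begin{proof}
Extend $\theta$ to a function in $C_c^\infty(\R^3)$. By Step 1 of the proof of Lemma \ref{flowlem}, there is a separated field $U$ so close to $\nabla\theta$ that $U\cdot\nabla\theta>0$ on $\overline\Omega$. Put $\varphi=-c\,\theta$ with $c$ large. Then properties i)--iii) of Lemma \ref{flowlem} hold. Property iv) was used only to obtain $u(0)=v_0$ when $\sigma_0=0$. The rest of Sections \ref{sec2} and \ref{sec3} applies without change.
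\end{proof}

\begin{rem}
One can take $\theta=x_1$ whenever the first component of $n$ vanishes on $\partial\Omega\setminus\Sigma$. This covers every domain with $\Sigma=\partial\Omega$, and straight pipes of arbitrary cross section controlled through smooth end caps. For general $(\Omega,\Sigma)$ we do not know whether the internal variable can be removed.
\end{rem}

\end{document}
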